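\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{cond}[equation]{Conditions}
\newtheorem{ex}[equation]{Example}
\newtheorem{remarks}[equation]{Remarks}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\oK}{\overline{K}}
\newcommand{\ot}{\otimes}
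\newcommand{\Wedge}{{\textstyle\bigwedge}}

\begin{document}

\title[Deformations of group algebras of $p$-groups]
{Group algebras of $p$-groups that stay local under every deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that if $G$ is a special $p$-group with sufficiently general commutator map, then
every formal deformation of its modular group algebra is a local algebra with nilpotent
commutator ideal. The Donald--Flanigan conjecture, which predicts a separable deformation,
thus fails for at least $p^{2m^3/27-O(m^2)}$ groups of order $p^m$. The leading exponent is
that of the number of all groups of this order. We prove the conjecture for all $p$-groups
that are cyclic extensions of abelian groups, and we show that, over algebraically closed
fields, the least order of a finite group for which it fails is $32$.
\end{abstract}

\maketitle

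%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

The Hochschild cohomology $\HH^*(A)$ of an associative algebra $A$ governs its deformations.
Gerstenhaber~\cite{G,G2} showed that first order deformations are classified by $\HH^2(A)$,
and that the obstructions to extending them are built from the operation underlying his
bracket. A long-standing test for this theory is the group algebra $kG$ of a finite group over
a field whose characteristic $p$ divides $|G|$. In 1974, Donald and Flanigan~\cite{DF}
conjectured that $kG$ always deforms to a separable algebra, so that Maschke's Theorem is
restored by deformation. They proved this for abelian groups. It is also known for groups with
a cyclic or a normal abelian Sylow $p$-subgroup~\cite{S,GS}, for symmetric groups~\cite{GS2},
and for most finite reflection groups~\cite{GGS}. The conjecture implies
$\HH^1(kG)\neq 0$~\cite{GGr}, which is true by the classification of finite simple
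groups~\cite{FJL}. It is recorded as open in~\cite{ABR}.

For nonabelian $p$-groups, progress has come one family at a time. Dihedral groups were
treated by Erdmann and Schaps~\cite{ES}. The quaternion group $Q_8$ was put forward as a
counterexample in~\cite{GG}, but Barnea and Ginosar~\cite{BG} constructed a separable
deformation of its group algebra. More recently, Ginosar~\cite{Gi} settled the generalized
quaternion groups, and Ginosar and Amsalem~\cite{GA} a family of metacyclic groups.

In this paper, we determine what happens for a general special $p$-group $G$. If $C$ is its
center, then $kG$ is a tensor product over $kC$ of commutative algebras, twisted by a
bicharacter with values in $C$. It is an analog of the twisted tensor products of Bergh and
Oppermann~\cite{BO}, and of the quantum complete intersections whose Gerstenhaber brackets were
computed by Grimley, Nguyen, and Witherspoon~\cite{GNW}, in which the twisting parameters lie
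in the nonreduced ring $kC$. Our main results are as follows.
\begin{enumerate}
\item In Section~\ref{sec:main}, we prove that if the commutator map of $G$ satisfies two rank
conditions (Conditions~\ref{conditions}), or if $G$ is an extraspecial $2$-group of order at
least $32$ other than $D_8\circ D_8$, then \emph{every} deformation of $kG$ is local and has a
nilpotent commutator ideal (Theorem~\ref{main-theorem}). So a deformation never produces even a
second simple module. The rank conditions hold for Heisenberg groups over $\F_{p^3}$ of order
at least $p^{15}$, for almost all commutator maps in a wide range of dimensions, and for at
least
$$p^{\frac{2}{27}m^3-O(m^2)}$$
groups of order $p^m$ (Corollary~\ref{count}). By Higman and Sims~\cite{H,Si}, the number of all
groups of order $p^m$ is $p^{\frac{2}{27}m^3+O(m^{8/3})}$.
\item In Section~\ref{sec:sep}, we prove the Donald--Flanigan conjecture, over every field, for
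all $p$-groups having an abelian normal subgroup with cyclic quotient
(Theorem~\ref{cyclic-ext}). This class contains all metacyclic $p$-groups and all groups of
order at most $p^4$. We also prove it for $\SL_2(\F_3)$ in characteristic $2$ over fields
containing $\F_4$, and for the direct product of any group of order $p^m$ with $(\Z/p)^m$.
\item Combining (1) and (2), we show that over algebraically closed fields the least order of a
finite group for which the conjecture fails is $32$ (Corollary~\ref{thirty-two}). It is attained
by the central product $D_8\circ Q_8$.
\end{enumerate}

A statement about all deformations requires control of obstructions of every order. Instead of
computing iterated brackets of Hochschild cochains, we put a family of filtrations on a given
deformation, each with a commutative associated graded algebra (Section~\ref{sec:filt}). The
obstructions then become linear equations for a Poisson bracket (Section~\ref{sec:brackets}).
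They come from the Jacobi identity and from the identity $(\ad X)^p=\ad(X^p)$. That the latter
constrains quantizations in characteristic $p$ is the idea behind the restricted Poisson
structures of Bezrukavnikov and Kaledin~\cite{BK}. For (2) we follow the outline
of~\cite{BG,GA}, deforming a normal subgroup first and a cyclic extension second. The new step
there is an equivariant smoothing that works for every abelian normal subgroup.

In all that follows, $k$ is a field of characteristic $p>0$. We put $\cO=k[[t]]$ and
$K=k((t))$, and $\oK$ is an algebraic closure of $K$.

%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{sec:prelim}

In this section, we fix terminology and prove two lemmas on alternating forms.

A \emph{deformation} of a finite dimensional $k$-algebra $A$ is an $\cO$-algebra $\Lambda$,
free of finite rank over $\cO$, with an isomorphism $\Lambda/t\Lambda\cong A$. We call it
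\emph{separable} if $\Lambda\ot_{\cO}\oK$ is a product of matrix algebras, and \emph{local} if
$\Lambda\ot_{\cO}\oK$ is a local algebra. Its \emph{commutator ideal} is the ideal generated by
all $[\lambda,\mu]=\lambda\mu-\mu\lambda$.

A nonabelian finite $p$-group $G$ is \emph{special} if its center $C$ equals its commutator
subgroup, and both $C$ and $V=G/C$ are elementary abelian. It is \emph{extraspecial} if in
addition $|C|=p$. Fix a basis $z_1,\ldots,z_c$ of $C$, and elements $g_1,\ldots,g_d\in G$ whose
images $v_1,\ldots,v_d$ are a basis of $V$. We write $V$ additively, and $V^*$ is its
$\F_p$-dual. Alternating forms $\omega_1,\ldots,\omega_c\in\Wedge^2V^*$ are defined by
$$
 ghg^{-1}h^{-1}=\prod_{a=1}^c z_a^{\omega_a(gC,hC)} .
$$
They are linearly independent, because $C$ is the commutator subgroup. For each $v\neq0$ some
$\omega_a(\cdot,v)$ is nonzero, because $C$ is the center. Our main theorem applies under the
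following stronger assumptions.

\begin{cond}\label{conditions}
\mbox{}
\begin{itemize}
\item[(a)] For each nonzero $v\in V$, the linear forms
$\omega_1(\cdot,v),\ldots,\omega_c(\cdot,v)$ span a space of dimension at least $3$.
\item[(b)] For each hyperplane $H\subset V$, the map $(H^*)^c\to\Wedge^3H^*$ given by
$(\delta_a)\mapsto\sum_a\delta_a\wedge\omega_a|_H$ is injective.
\end{itemize}
\end{cond}

These conditions do not depend on the chosen bases, and they do not involve the $p$th power map
of $G$.

\begin{lemma}\label{injective}
Suppose that $G$ satisfies Conditions~\ref{conditions}, or is extraspecial with $d\geq4$. Then the
map $(V^*)^c\to\Wedge^3V^*$ given by $(\delta_a)\mapsto\sum_a\delta_a\wedge\omega_a$ is injective.
\end{lemma}

\begin{proof}
In the first case, an element of the kernel restricts to $0$ on every hyperplane. In the second,
$\delta\wedge\omega_1=0$ with $\delta\neq0$ would make $\omega_1$ a multiple of $\delta$ in the
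exterior algebra, hence of rank at most $2$.
\end{proof}

Let $\sigma$ be a positive real number. Give the polynomial ring $S=k[t,Z_1,\ldots,Z_c]$ the
grading with $\deg t=1$ and $\deg Z_a=\sigma$. Tensor products with $\Wedge^jV^*$ are taken over
$\F_p$.

\begin{lemma}\label{division}
Assume Conditions~\ref{conditions}, and let $0\neq v\in V$. Let
$$
 \nu\in S\ot V^*,\qquad \delta_1,\ldots,\delta_c\in tS\ot V^*,\qquad e\in tS\ot\Wedge^2V^*
$$
be homogeneous of degrees $\sigma$, $p\sigma$, and $(p-1)\sigma$, respectively. Suppose that
$\nu\equiv\sum_aZ_a\omega_a(\cdot,v)$ modulo $t$ and that
$\sum_a\delta_a\wedge\omega_a+\nu\wedge e=0$. Then
$$
 e=\sum_a u_a\omega_a+\nu\wedge\eta
$$
for some $u_a\in tS$ of degree $(p-1)\sigma$ and $\eta\in tS\ot V^*$ of degree $(p-2)\sigma$.
\end{lemma}

\begin{proof}
Let $L$ be the fraction field of $S$, and consider the linear map
$$
 (L\ot V^*)^c\longrightarrow L\ot\Wedge^4V^*,\qquad
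 (\gamma_a)\mapsto \nu\wedge\sum_a\gamma_a\wedge\omega_a .
$$
Its kernel contains $(L\nu)^c$, so its rank is at most $c(d-1)$. Specialize $t$ to $0$ and the
$Z_a$ to elements of $\F_p$ so that $\nu$ becomes a nonzero $\overline{\nu}\in V^*$. A form is
killed by $\overline{\nu}\wedge$ exactly when it vanishes on $\Ker\overline{\nu}$. By
Condition~\ref{conditions}(b), the specialized map has rank $c(d-1)$. The kernel over $L$ is
therefore $(L\nu)^c$. It contains $(\delta_a)$, so $\nu\wedge\delta_a=0$ for all $a$.

By Condition~\ref{conditions}(a), three of the coefficients $\nu(v_i)$, together with $t$, are
part of a set of polynomial generators of $S$. So the Koszul complex
$(S\ot\Wedge^{\bullet}V^*,\nu\wedge)$ is exact in degrees $0,1,2$, and so is its reduction
modulo $t$ \cite[Theorem~17.4]{E}. Exactness in degree $1$ gives $\delta_a=-u_a\nu$ with $u_a$
homogeneous, and $t$ divides $u_a$ since it divides $\delta_a$. Now
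$\nu\wedge(e-\sum_au_a\omega_a)=0$, and exactness in degree $2$ gives a homogeneous $\eta$.
Finally $\nu\wedge\eta\equiv0$ modulo $t$, so $\eta\equiv\lambda\nu$ modulo $t$ for some
homogeneous $\lambda\in S$. Replace $\eta$ by $\eta-\lambda\nu$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%

\section{Separable deformations for some finite groups}\label{sec:sep}

This section contains our positive results. The proof of the main theorem does not depend on it.

\subsection*{Cyclic extensions of abelian groups}
We will use the following theorem of Torrecillas and Weigel~\cite[Theorem~A]{TW}: If $\Gamma$ is
a finite cyclic $p$-group, then a $\Z_p\Gamma$-lattice $M$ is a permutation module if and only if
$\mathrm{H}^1(H,M)=0$ for all subgroups $H$ of $\Gamma$.

\begin{lemma}\label{smoothing}
Let a finite cyclic $p$-group $\Gamma$ act on a finite abelian $p$-group $A$. Then $kA$ has a
commutative deformation $B$, with an action of $\Gamma$ lifting the given one, such that:
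\begin{itemize}
\item[(i)] $B\ot_{\cO}\oK$ is the algebra of functions on a finite $\Gamma$-set $Y$, and
$Y\cong\Hom(A,\C^{\times})$ as $\Gamma$-sets;
\item[(ii)] each element of $A^{\Gamma}$ lifts to a $\Gamma$-invariant unit of $B$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I$ be the $\Gamma$-set underlying $A$, and let $M$ be the kernel of the natural map
$\Z_pI\to A$. This map is surjective on $H$-fixed points, and $\mathrm{H}^1(H,\Z_pI)=0$, so
$\mathrm{H}^1(H,M)=0$ for each subgroup $H$. Thus $M$ is a permutation module. It has the same
character as $\Z_pI$, and $\Gamma$ is cyclic, so it has a permuted basis indexed by $I$. The
completed group algebra of $\Z_pI$ is $k[[u_i\mid i\in I]]$. We obtain
$$
 kA=k[[u_i\mid i\in I]]/(f_i\mid i\in I),\qquad \gamma u_i=u_{\gamma i},\quad
 \gamma f_i=f_{\gamma i}\quad(\gamma\in\Gamma),
$$
where $1+u_a$ maps to $a$. By Nakayama's Lemma, truncating the $f_i$ in a high degree does not
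change the ideal. So we may regard $f=(f_i)$ as an equivariant polynomial map from the affine
space with coordinates $u_i$ to itself. Let $\cL$ be the $k$-space of all such maps of degree at
most $\max\{\deg f,\,4|\Gamma|^2+1\}$.

We claim that a general $F\in\cL\ot_k\oK$ has invertible derivative at each of its zeros. Let
$x\in\oK{}^I$ have stabilizer $H$, and put $n_H=|I/H|=\dim(\oK{}^I)^H$. Choose a polynomial $\ell$
of degree at most $|\Gamma|$ that is $1$ at $x$ and $0$ at the other points of its orbit. Let
$\rho$ be the product of the $H$-translates of $1-(1-\ell^2)^2$. Then $\rho$ is $H$-invariant,
$\rho\equiv1$ modulo $\m_x^2$, and $\rho\in\m_{x'}^2$ at the other points $x'$ of the orbit. If
$J$ is an $H$-equivariant affine map, then the sum of the $\Gamma/H$-translates of $\rho J$ lies
in $\cL\ot_k\oK$ and has the same value and derivative at $x$ as $J$. Taking $J$ constant, we see
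that $F(x)=0$ defines a subspace of codimension $n_H$. Taking $J(u)=u-x$, we see that $\det dF(x)$
is not identically zero on this subspace. So the maps with a degenerate zero at $x$ form a set of
codimension at least $n_H+1$. The points with stabilizer $H$ form a variety of dimension at most
$n_H$, and the claim follows.

Since $\cO$ is infinite, $f+t(\cL\ot_k\cO)$ is Zariski dense in $\cL\ot_k\oK$. Choose a general
$F$ in this set, and let $B=\cO[[u_i\mid i\in I]]/(F_i\mid i\in I)$. The $F_i$ and $t$ are a system
of parameters in a regular local ring, hence a regular sequence. So $B$ is a deformation of $kA$.
It is generated over $\cO$ by the $u_i$, so the spectrum $Y$ of $B\ot_{\cO}\oK$ is a closed
subscheme of the zero scheme of $F$, which is finite and reduced.

For a subgroup $H$, the quotient of $B$ by all $u_{hi}-u_i$, $h\in H$, is presented by $n_H$
variables and $n_H$ equations. Its reduction is $kA_H$, where $A_H$ is the group of coinvariants.
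By the same argument it is free over $\cO$, so $|Y^H|=|A_H|=|\Hom(A,\C^{\times})^H|$. These numbers
determine a $\Gamma$-set, which proves (i). For (ii), lift $a\in A^{\Gamma}$ to $1+u_a$.
\end{proof}

\begin{thm}\label{cyclic-ext}
Let $G$ be a finite $p$-group having an abelian normal subgroup $A$ with $G/A$ cyclic. Then $kG$
has a separable deformation $\Lambda$ for which $\Lambda\ot_{\cO}\oK$ has the same matrix sizes as
$\C G$. In particular, this holds if $G$ is metacyclic or if $|G|\leq p^4$.
\end{thm}

\begin{proof}
Let $\Gamma=G/A$ have order $n$, and let $g\in G$ map to a generator $\theta$. Take $B$ and $Y$ as
in Lemma~\ref{smoothing}, and lift $g^n\in A^{\Gamma}$ to an invariant unit $s\in B$. For each
proper divisor $m$ of $n$, let $\varepsilon_m$ be the characteristic function of the union of the
orbits of size $m$ in $Y$. It lies in the \'etale algebra $B\ot_{\cO}K$ by Galois descent. Choose
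$r$ with all $t^r\varepsilon_m\in tB$. In the skew polynomial ring $B[y;\theta]$, the element
$$
 \Phi=y^n-\sum_{m\mid n,\ m<n}t^r\varepsilon_m y^m-s
$$
is central, since $\theta^m$ fixes the support of $\varepsilon_m$ pointwise. It is monic and
reduces to $y^n-g^n$. So $\Lambda=B[y;\theta]/(\Phi)$ is a deformation of $kG$.

Over $\oK$, the algebra $\Lambda$ has one direct factor for each orbit in $Y$. For an orbit of
size $m$ this factor is $\oK{}^m[y;\theta]/(\varphi(y^m))$. Here $\varphi(w)=w^{n/m}-t^rw-s_0$ if
$m<n$, and $\varphi(w)=w-s_0$ if $m=n$, where $s_0\neq0$ is the value of $s$ on the orbit. In both
cases $\varphi$ has $n/m$ distinct nonzero roots. So the factor is a product of $n/m$ copies of
$M_m(\oK)$. By Clifford theory, an orbit of size $m$ in $\Hom(A,\C^{\times})$ likewise contributes
$n/m$ copies of $M_m(\C)$ to $\C G$.

For the last statement, recall that a nontrivial group of order at most $p^4$ has an abelian
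subgroup of index $p$.
\end{proof}

\subsection*{The group $\SL_2(\F_3)$}
Schaps~\cite{S2} suggested this group as a possible counterexample. The presentation of $kQ_8$
used below goes back to Dade~\cite{D}.

\begin{prop}\label{SL23}
If $k$ contains $\F_4$, then $k\SL_2(\F_3)$ has a separable deformation.
\end{prop}

\begin{proof}
Write $\SL_2(\F_3)=Q_8\rtimes\Z/3$, where $\Z/3$ cyclically permutes elements $g_1,g_2,g_3$ of
order $4$ with $g_1g_2=g_3$. Let $z=g_1^2$, and let $\zeta\in k$ be a primitive cube root of $1$.
The eigenvectors $x=g_1+\zeta g_2+\zeta^2g_3$ and $y=g_1+\zeta^2g_2+\zeta g_3$ generate $kQ_8$.
Multiplying out gives $x^2=(1+z)y=yxy$ and $y^2=(1+z)x=xyx$.

In the complete algebra $k\langle\!\langle x,y\rangle\!\rangle/(x^2-yxy,\,y^2-xyx)$ we have
$x^2y=y(x^2y)x$, so $x^2y=0$. Similarly $y^2x=0$. It follows that alternating words of length $5$
vanish, and $xyxy=x^3=yxyx$. The algebra is therefore spanned by $1,x,y,xy,yx,xyx,yxy,xyxy$, and so
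it equals $kQ_8$. Now let
$$
 \Lambda=\cO\langle\!\langle x,y\rangle\!\rangle/(x^2-yxy-ty,\ y^2-xyx-tx),
$$
the quotient by the closed ideal. Its reduction is $kQ_8$, so it is generated by $8$ elements as an
$\cO$-module. Let $a\in t\cO$ be the root of $a^2+a+t=0$. Then $\Lambda$ has four characters, sending
$(x,y)$ to $(0,0)$ or to $(\lambda a,\lambda^2a)$ with $\lambda^3=1$. It also has the absolutely
irreducible representation $x\mapsto E_{12}$, $y\mapsto tE_{21}$ of dimension $2$. Hence $\Lambda$
is free of rank $8$ and $\Lambda\ot_{\cO}K\cong K^4\times M_2(K)$. The action of $\Z/3$ preserves
the relations of $\Lambda$, and $3$ is invertible in $k$. So $\Lambda\rtimes\Z/3$ is the required
deformation.
\end{proof}

\subsection*{Direct products}
The conjecture becomes true for any $p$-group after adding an elementary abelian direct factor.

\begin{prop}\label{stable}
If $|G|=p^m$, then $k[G\times(\Z/p)^m]$ has a deformation $\Lambda$ with
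$\Lambda\ot_{\cO}K\cong M_{|G|}(K)$.
\end{prop}

\begin{proof}
Let $J$ be the radical of $kG$, and let $M_n$ be the annihilator of $J^{n+1}$ in the algebra $k^G$
of functions on $G$. This is an increasing multiplicative filtration. It is stable under
translation, and $G$ acts trivially on $\gr k^G$. By Quillen's theorem~\cite{Q}, $\gr kG$ is the
restricted enveloping algebra of a Lie algebra of dimension $m$. Its dual algebra $\gr k^G$ is
thus $k[u_1,\ldots,u_m]/(u_1^p,\ldots,u_m^p)\cong k[(\Z/p)^m]$. The Rees algebra
$B=\sum_n\cO t^nM_n\subset K^G$ is a deformation of $\gr k^G$. Take $\Lambda=B\rtimes G$, and note
that $K^G\rtimes G\cong M_{|G|}(K)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%

\section{Filtrations for special $p$-groups}\label{sec:filt}

Let $G$ be a special $p$-group, with the notation of Section~\ref{sec:prelim}, and let $\Lambda$
be any deformation of $kG$.

A \emph{frame} is a choice of elements $X_1,\ldots,X_d$ and $Z_1,\ldots,Z_c$ of $\Lambda$ lifting
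$g_1,\ldots,g_d$ and $z_1-1,\ldots,z_c-1$. The $X_i$ are units. For $v=\sum n_iv_i$ with
$0\leq n_i<p$, put $X^v=X_1^{n_1}\cdots X_d^{n_d}$. For $0\leq\alpha_a<p$, put
$Z^{\alpha}=Z_1^{\alpha_1}\cdots Z_c^{\alpha_c}$ and $|\alpha|=\sum\alpha_a$. The products
$Z^{\alpha}X^v$ are an $\cO$-basis of $\Lambda$. So each element of $\Lambda$ has a unique
expansion, with coefficients in $k$, in the \emph{terms} $t^nZ^{\alpha}X^v$.

Given $\sigma>0$, we assign to $t^nZ^{\alpha}X^v$ the \emph{weight} $n+|\alpha|\sigma$. Let $F^w$
(respectively, $F^{>w}$) consist of the elements all of whose terms have weight at least $w$
(respectively, greater than $w$). Let $\cP$ be the $\cO$-span of the $Z^{\alpha}$, and put
$$
 U_{ij}=X_iX_jX_i^{-1}X_j^{-1},\qquad \ell_{ij}=\sum_a\omega_a(v_i,v_j)Z_a .
$$

\begin{cond}\label{admissible}
We call the frame \emph{$\sigma$-admissible} if, for all indices:
\begin{itemize}
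\item[(a)] $U_{ij}-1-\ell_{ij}\in F^{\sigma}$;
\item[(b)] $U_{ij}\in\cP+F^{(p-1)\sigma}$;
\item[(c)] $[X_i,Z_a]\in F^{p\sigma}$;
\item[(d)] $Z_a^p\in F^{p\sigma}$;
\item[(e)] $[Z_a,Z_{a'}]\in F^{2\sigma}$.
\end{itemize}
A condition is \emph{strict} if it holds with $F^{>w}$ in place of $F^w$.
\end{cond}

We will show, for the groups in our main theorem, that there are $\sigma$-admissible frames for
arbitrarily large $\sigma$. The next lemma sets up an induction.

\begin{lemma}\label{step}
Let $N=p!$. Every frame is $\frac1N$-admissible. If $\sigma\in\frac1N\Z$ and a frame satisfies all
of Conditions~\ref{admissible} strictly, then it is $(\sigma+\frac1N)$-admissible.
\end{lemma}

\begin{proof}
Each condition asks that $n+|\alpha|\sigma\geq l\sigma$ for certain terms $t^nZ^{\alpha}X^v$, where
$l\in\{1,2,p-1,p\}$. This is automatic when $|\alpha|\geq l$. The relations of $kG$ show that the
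terms with $|\alpha|<l$ have $n\geq1$. For these the requirement is $\sigma\leq n/(l-|\alpha|)$,
and the right side is a positive element of $\frac1N\Z$.
\end{proof}

\begin{lemma}\label{filtration}
For a $\sigma$-admissible frame and all $w,w'\geq0$,
$$
 F^wF^{w'}\subset F^{w+w'},\qquad [F^w,F^{w'}]\subset F^{w+w'+\sigma},\qquad
 [Z_a,F^w]\subset F^{w+p\sigma}.
$$
In particular, Condition~\ref{admissible}(e) is strict.
\end{lemma}

\begin{proof}
Let $\widetilde F^w$ be the $\cO$-span of all $t^nW$, where $W$ is a word in the $X_i$ and $Z_a$
having $r$ letters $Z$, and $n+r\sigma\geq w$. This filtration is multiplicative and contains $F^w$.
In $kG$, every word can be put in normal form by finitely many uses of the rules
\begin{gather*}
 X_iZ_a\to Z_aX_i,\qquad Z_{a'}Z_a\to Z_aZ_{a'}\ \ (a'>a),\qquad Z_a^p\to0,\\
 X_iX_j\to\prod_a(1+Z_a)^{\omega_a(v_i,v_j)}X_jX_i\ \ (i>j),\qquad
 X_i^p\to\prod_a(1+Z_a)^{q_{ia}},
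\end{gather*}
where $g_i^p=\prod_az_a^{q_{ia}}$. No rule produces a word with fewer letters $Z$. Suppose the left
side of a rule has $r$ letters $Z$. By (c), (d), and (e), the difference of its two sides in
$\Lambda$ lies in $F^{r\sigma}\cap t\Lambda=tF^{r\sigma-1}$. It follows that
$\widetilde F^w\subset F^w+t\widetilde F^{w-1}$ for all $w$. Iterating gives
$\widetilde F^w\subset F^w+t^m\Lambda$ for all $m$, and so $\widetilde F^w=F^w$. This proves the
first inclusion.

We have $[X_i,X_j]=(U_{ij}-1)X_jX_i\in F^{\sigma}$ and $[X_i,Z_a]\in F^{p\sigma}\subset
F^{2\sigma}$. By the Leibniz rule, $\ad X_i$ raises weights by at least $\sigma$. The remaining
inclusions will follow in the same way once we know that $[Z_a,Z_{a'}]\in F^{(p+1)\sigma}$.

Suppose instead that the least weight $\mu$ of a term in any $[Z_a,Z_{a'}]$ is less than
$(p+1)\sigma$. Then $\ad Z_a$ raises weights by at least $\mu-\sigma$. Apply $\ad Z_a$ to
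$U_{ij}-1=[X_i,X_j]X_i^{-1}X_j^{-1}$. The Jacobi identity and (c) give
$[Z_a,U_{ij}]\in F^{(p+1)\sigma}$. Modulo $F^{>\sigma}$, the element $U_{ij}-1-\ell_{ij}$ is a
combination of terms $t^{\sigma}X^v$, and $\ad Z_a$ sends these into $F^{(p+1)\sigma}$ as well.
Hence $[Z_a,\ell_{ij}]\in F^{>\mu}$. The $\ell_{ij}$ have the same span as the $Z_{a'}$, so this
contradicts the choice of $\mu$.
\end{proof}

\begin{lemma}\label{same}
Suppose that $(X_i,Z_a)$ is $\sigma$-admissible and that $(X_i',Z_a')$ is another frame with all
$Z_a'\in F^{\sigma}$. Then the two frames define the same spaces $F^w$ and $F^{>w}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{filtration}, each new space is contained in the old one. The two have the same
finite codimension in $\Lambda$, as one sees by counting terms.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%

\section{Brackets for admissible frames}\label{sec:brackets}

Fix a $\sigma$-admissible frame. By Lemma~\ref{filtration}, $\gr\Lambda=\bigoplus_wF^w/F^{>w}$ is a
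commutative algebra, and the commutator induces on it a Poisson bracket $\{\cdot,\cdot\}$ of degree
$\sigma$. The \emph{$w$-symbol} of an element of $F^w$ is its class in $F^w/F^{>w}$. The degree $0$
part of $\gr\Lambda$ is the group algebra $kV$, with basis the symbols $x^v$ of the $X^v$.

We identify $\gr\Lambda$, as a vector space, with the elements of $S\ot_kkV$ that have degree less
than $p$ in each $Z_a$. Products may be computed in $S\ot_kkV$ as long as no exponent of a $Z_a$
reaches $p$. We will often use that an element of $tS$ of degree at most $l\sigma$, for an integer
$l$, has total degree at most $l-1$ in the $Z_a$.

Write $U_{ij}=Q_{ij}+E_{ij}$, where $Q_{ij}\in\cP$ and $E_{ij}$ is the sum of the terms with
$v\neq0$. Thus $E_{ij}\in F^{(p-1)\sigma}\cap t\Lambda$. Put
$D_i(\lambda)=X_i\lambda X_i^{-1}-\lambda=[X_i,\lambda]X_i^{-1}$. Put $\tau=t^{\sigma}$ if $\sigma$
is an integer; otherwise put $\tau=0$ and take the forms $b_v$ below to be $0$. We name the
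following symbols:
$$
\begin{array}{lll}
 \text{the $\sigma$-symbol of }U_{ij}-1 &\text{is}& \ell_{ij}+\tau\sum_v b_v(v_i,v_j)x^v,\\[3pt]
 \text{the $(p-1)\sigma$-symbol of }E_{ij} &\text{is}& \sum_v e_v(v_i,v_j)x^v,\\[3pt]
 \text{the $p\sigma$-symbol of }D_i(Z_a) &\text{is}& \sum_v \delta_{a,v}(v_i)x^v,\\[3pt]
 \text{the $p\sigma$-symbol of }Z_a^p &\text{is}& \sum_v h_{a,v}x^v .
\end{array}
$$
Here $b_v\in k\ot\Wedge^2V^*$, $\ e_v\in tS\ot\Wedge^2V^*$ with $e_0=0$,
$\ \delta_{a,v}\in tS\ot V^*$, and $h_{a,v}\in tS$. The forms $b_v$ and $e_v$ are alternating because
$U_{ii}=1$, $\ U_{ji}=U_{ij}^{-1}$, and $\cP+F^{p\sigma}$ is a subalgebra. Note that
Condition~\ref{admissible}(b) is strict exactly when all $e_v$ vanish.

If $p>2$, then $b_v=0$ for $v\neq0$, and $\{x^s,Z_a\}=0$ for all $s\in V$. If $p=2$, then
$e_v=\tau b_v$ for $v\neq0$, and $\{x^s,Z_a\}=\sum_v\delta_{a,v}(s)x^{v+s}$. For every $p$, put
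$$
 \pi=\sum_aZ_a\omega_a+\tau b_0\in S\ot\Wedge^2V^* .
$$
The Leibniz rule gives, for $s,s'\in V$,
\begin{equation}\label{poisson}
 \{x^s,x^{s'}\}=\Big(\pi(s,s')+\tau\sum_{v\neq0}b_v(s,s')x^v\Big)x^{s+s'} .
\end{equation}

We begin with the constraint imposed by the Jacobi identity.

\begin{lemma}\label{jacobi}
If $p>2$, or if all the $e_v$ vanish, then for each $v\in V$,
\begin{equation}\label{eqn:jacobi}
 \sum_a\delta_{a,v}\wedge\omega_a+\pi(\cdot,v)\wedge e_v=0 .
\end{equation}
If $p=2$, then the part of the left side that is linear in the $Z_a$ always vanishes.
\end{lemma}

\begin{proof}
Let $\kappa_i=1+D_i$ be conjugation by $X_i$. Conjugating $X_l$ by the two sides of
$X_iX_j=U_{ij}X_jX_i$ gives
$$
 \kappa_i(U_{jl})\,U_{il}\,\kappa_l(U_{ij})=U_{ij}\,\kappa_j(U_{il})\,U_{jl}.
$$
By Lemma~\ref{filtration}, each $D_i(U_{jl})$ lies in $F^{p\sigma}$. Moreover the $U$'s commute
modulo $F^{>p\sigma}$, since $[\cP,F^{\sigma}]\subset F^{(p+1)\sigma}$ and the commutator of two
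$E$'s lies in $F^{(2p-1)\sigma}$. As the $U$'s are congruent to $1$ modulo $F^{\sigma}$, we obtain
$$
 D_i(U_{jl})-D_j(U_{il})+D_l(U_{ij})\in F^{>p\sigma}.
$$
The coefficient of $Z_a$ in $Q_{jl}$ is $\omega_a(v_j,v_l)$ modulo $t$. So the $p\sigma$-symbol of
$D_i(Q_{jl})$ is $\sum_{a,v}\delta_{a,v}(v_i)\omega_a(v_j,v_l)x^v$. If $p>2$, then by
(\ref{poisson}) the $p\sigma$-symbol of $D_i(E_{jl})$ is $\sum_v\pi(v_i,v)e_v(v_j,v_l)x^v$. If $p=2$,
then $e_v$ does not involve the $Z_a$. The symbol is then given by the same formula, plus
contributions that are free of the $Z_a$ and vanish when all $e_v$ do. Now compare coefficients of
$x^v$.
\end{proof}

The other constraints come from the identity $[X^p,Y]=(\ad X)^p(Y)$.

\begin{lemma}\label{powers}
For each $s\in V$, we have $(X^s)^p\in\cP+(F^{(p-1)\sigma}\cap t\Lambda)$. More precisely, the sum
$f$ of the terms of $(X^s)^p$ with $v\neq0$ lies in $F^{(p-1)\sigma}\cap t\Lambda$.
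\end{lemma}

\begin{proof}
Since $p$th powers in $G$ lie in $C$, we have $f\in t\Lambda$. Both
$[(X^s)^p,X_j]=(\ad X^s)^p(X_j)$ and $[\cP,X_j]$ lie in $F^{p\sigma}$, so
$[f,X_j]\in F^{p\sigma}$ for all $j$. Suppose that the least weight $w$ of a term of $f$ is less
than $(p-1)\sigma$, and let $\sum_{v\neq0}f_vx^v$ be its $w$-symbol. The $f_v$ have degree at most
$p-2$ in the $Z_a$, and $\{\sum_v f_vx^v,x^{v_j}\}=0$ for all $j$. If $p>2$, this says that
$f_v\,\pi(v,v_j)=0$ in $S$. If $p=2$, its part linear in the $Z_a$ says that
$f_v\sum_aZ_a\omega_a(v,v_j)=0$. For each $v\neq0$ some $\omega_a(v,v_j)$ is nonzero. So all $f_v$
vanish, a contradiction.
\end{proof}

For extraspecial $2$-groups, the next lemma takes the place of Lemma~\ref{division}.

\begin{lemma}\label{extraspecial}
Let $G$ be an extraspecial $2$-group of order at least $32$, other than $D_8\circ D_8$. Then for
each $v\neq0$ we have $e_v=\lambda_v\tau\omega_1$ for some $\lambda_v\in k$.
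\end{lemma}

\begin{proof}
We may assume that $\sigma$ is an integer, as otherwise $e_v=0$. Write $Z=Z_1$ and
$\omega=\omega_1$. Let $q$ be the quadratic form on $V$ given by $g^2=z_1^{q(gC)}$; its polar form
is $\omega$. Fix $v\neq0$, and put $b=b_v$ and $\nu=\omega(\cdot,v)$. Let $\delta\in k\ot V^*$ and
$h\in k$ be the coefficients of $\tau Z$ in $\delta_{1,v}$ and $h_{1,v}$.

For $s,s'\in V$, we compare the coefficients of $\tau Zx^{v+s'}$ in the $2\sigma$-symbols of
$$
 [X^s,[X^s,X^{s'}]]=[(X^s)^2,X^{s'}].
$$
Write $\{x^s,x^{s'}\}=\theta x^{s+s'}$, where $\theta=Z\omega(s,s')+\tau\sum_{v'}b_{v'}(s,s')x^{v'}$.
Since $(x^s)^2=1$, the symbol of the left side is
$\{x^s,\theta\}x^{s+s'}+\theta^2x^{s'}$. The required coefficient is
$$
 \omega(s,s')\delta(s)+b(s,s')\nu(s)+\omega(s,s')h .
$$
On the right side, Lemma~\ref{powers} gives $(X^s)^2=f'+f''Z+f$, where $f',f''\in\cO$ and
$f''\equiv q(s)$ modulo $t$, and where $f$ has $\sigma$-symbol in $\tau\,kV$. The required
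coefficient is therefore $q(s)\delta(s')$ plus a multiple of $\nu(s')$, the multiplier being
independent of $s'$. Thus
\begin{equation}\label{eqn:two}
 (\delta(s)+h)\,\omega(s,\cdot)+\nu(s)\,b(s,\cdot)+q(s)\,\delta\in k\nu
 \qquad\text{for all }s\in V .
\end{equation}

Let $H=\Ker\nu$. Then $\omega$ induces a nondegenerate form on $H/\langle v\rangle$, which has
dimension $d-2\geq2$. We claim that there are $s_1,s_2\in H$ with $q(s_1)=q(s_2)=1$ whose classes in
$H/\langle v\rangle$ are distinct and nonzero. If $q(v)=1$, then every class contains a vector on
which $q$ is $1$. If $q(v)=0$, then $q$ descends to a nondegenerate quadratic form on
$H/\langle v\rangle$ with the same Arf invariant. This takes the value $1$ at least twice unless it
is a hyperbolic plane, which happens only for $G=D_8\circ D_8$. This proves the claim.

Restrict (\ref{eqn:two}) to $H$, taking $s=s_1$ and $s=s_2$. We find that $\delta|_H$ is a multiple of
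each of the two independent forms $\omega(s_i,\cdot)|_H$. So $\delta|_H=0$, that is,
$\delta=\lambda\nu$ with $\lambda\in k$. Taking $s=s_1$ again gives $h=0$. For $s\notin H$,
(\ref{eqn:two}) now says that $(b+\lambda\omega)(s,\cdot)\in k\nu$. Such vectors $s$ span $V$. So
the alternating form $b+\lambda\omega$ has rank at most $1$, and hence is $0$.
\end{proof}

Finally, we describe when the $e_v$ can be removed by a change of frame.

\begin{lemma}\label{change}
Suppose that for each $v\neq0$,
$$
 e_v=\sum_au_{a,v}\,\omega_a+\pi(\cdot,v)\wedge\eta_v,
$$
where $u_{a,v}\in tS$ has degree $(p-1)\sigma$ and $\eta_v\in tS\ot V^*$ has degree $(p-2)\sigma$.
Then there is a $\sigma$-admissible frame for which Condition~\ref{admissible}(b) is strict.
\end{lemma}

\begin{proof}
Choose $u_a\in F^{(p-1)\sigma}\cap t\Lambda$ with symbol $\sum_{v\neq0}u_{a,v}x^v$, and
$\xi_i\in F^{(p-2)\sigma}\cap t\Lambda$ with symbol $-\sum_{v\neq0}\eta_v(v_i)x^v$. If $p=2$, then
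$\eta_v=0$ for degree reasons, and we take $\xi_i=0$. Put
$$
 Z_a'=Z_a+u_a,\qquad X_i'=(1+\xi_i)X_i .
$$
By Lemma~\ref{same}, the filtration is unchanged. By Lemma~\ref{filtration}, the new frame satisfies
Conditions~\ref{admissible}(a), (c), (d), and (e). Its group commutators are
$$
 U_{ij}'=(1+\xi_i)(1+\kappa_i\xi_j)\,U_{ij}\,(1+\kappa_j\xi_i)^{-1}(1+\xi_j)^{-1},
$$
where $\kappa_i=1+D_i$. If $p>2$, the five factors commute modulo $F^{>(p-1)\sigma}$, since their
commutators lie in $F^{(2p-3)\sigma}+F^{p\sigma}$. So for every $p$,
$$
 U_{ij}'\equiv U_{ij}+D_i(\xi_j)-D_j(\xi_i)\pmod{F^{>(p-1)\sigma}} .
$$
Let $Q_{ij}'$ be obtained from $Q_{ij}$ by substituting $Z_a'$ for $Z_a$. Then
$Q_{ij}'\equiv Q_{ij}+\sum_a\omega_a(v_i,v_j)u_a$ modulo $F^{>(p-1)\sigma}$. Therefore
$U_{ij}'-Q_{ij}'$ lies in $F^{(p-1)\sigma}$, and by (\ref{poisson}) its symbol is
$$
 \sum_{v\neq0}\Big(e_v-\pi(\cdot,v)\wedge\eta_v-\sum_au_{a,v}\omega_a\Big)(v_i,v_j)\,x^v=0 .
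 \qedhere
$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%

\section{A locality theorem}\label{sec:main}

We are now ready to prove our main result. Recall that $p^c$ is the order of the center of the
special $p$-group $G$.

\begin{thm}\label{main-theorem}
Let $k$ be a field of characteristic $p$. Let $G$ be either a special $p$-group satisfying
Conditions~\ref{conditions}, or, when $p=2$, an extraspecial group of order at least $32$ other than
$D_8\circ D_8$. Then every deformation $\Lambda$ of $kG$ is local, and its commutator ideal $I$
satisfies
$$
 I\neq0,\qquad I^{c(p-1)+1}=0 .
$$
In particular, $\Lambda\ot_{\cO}K$ is not semisimple, and $kG$ has no separable deformation.
\end{thm}

\begin{remarks}
(i) In mixed characteristic, $\Z_pG$ is a deformation of $\F_pG$ with separable generic fiber. The
argument does not apply to it, since we use the identity $(\ad X)^p=\ad(X^p)$ in $\Lambda$ itself.

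(ii) By Theorem~\ref{cyclic-ext}, the conclusion is false for extraspecial groups of order $p^3$. By
Proposition~\ref{stable}, it can be destroyed by adding an elementary abelian direct factor. So the
existence of a separable deformation does not pass from a group to its direct factors.

(iii) We do not decide the case of $D_8\circ D_8$, or of extraspecial groups of order at least $p^5$
with $p$ odd. For odd $p$, our results place the least order of a $p$-group without a separable
deformation between $p^5$ and $p^{15}$.
\end{remarks}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
We first show that there is a $\sigma$-admissible frame for every positive $\sigma\in\frac1N\Z$,
where $N=p!$. By Lemma~\ref{step}, it is enough to show that a $\sigma$-admissible frame can be
replaced by one for which all of Conditions~\ref{admissible} are strict. Condition (e) is always
strict, by Lemma~\ref{filtration}.

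We start with (b). Suppose that $G$ satisfies Conditions~\ref{conditions}, and let $v\neq0$. If $p>2$,
apply Lemma~\ref{division} to equation (\ref{eqn:jacobi}), with $\nu=\pi(\cdot,v)$. If $p=2$, apply it
to the part of (\ref{eqn:jacobi}) that is linear in the $Z_a$, with
$\nu=\sum_aZ_a\omega_a(\cdot,v)$; here $\eta=0$ for degree reasons. In both cases $e_v$ has the form
required in Lemma~\ref{change}. If $G$ is extraspecial, the same is true by
Lemma~\ref{extraspecial}. After a change of frame we may thus assume that (b) is strict, that is,
that all $e_v$ vanish.

Lemma~\ref{jacobi} now gives $\sum_a\delta_{a,v}\wedge\omega_a=0$ for every $v\in V$. By
Lemma~\ref{injective}, all $\delta_{a,v}$ vanish, and so (c) is strict. Consequently, for every $p$,
$$
 \{x^s,Z_a\}=0,\qquad \{x^s,x^{s'}\}=\pi(s,s')x^{s+s'} .
$$

Next we treat (a) and (d) together, by computing the $p\sigma$-symbol of
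$(\ad X_i)^p(X_j)=[X_i^p,X_j]$ in two ways. By the formulas just displayed, the symbol of the left
side is
$$
 \pi(v_i,v_j)^p\,x^{v_j}
 =\Big(\sum_{a,v}h_{a,v}\,\omega_a(v_i,v_j)\,x^v+\tau^pb_0(v_i,v_j)^p\Big)x^{v_j}.
$$
By Lemma~\ref{powers}, $X_i^p$ is the sum of an element of $\cP$ and an element of $F^{(p-1)\sigma}$
with symbol $\sum_{v\neq0}f_{i,v}x^v$, where $f_{i,v}\in tS$. Since (c) is strict,
$[\cP,X_j]\subset F^{>p\sigma}$. So the symbol of the right side is
$\sum_{v\neq0}f_{i,v}\,\pi(v,v_j)\,x^{v+v_j}$. All the coefficients have degree less than $p$ in the
$Z_a$. We therefore have the following identities in $S$, for all $i,j$:
\begin{align}
 \sum_ah_{a,v}\,\omega_a(v_i,v_j)&=f_{i,v}\,\pi(v,v_j)\qquad(v\neq0),\label{eqn:nonzero}\\
 \sum_ah_{a,0}\,\omega_a(v_i,v_j)&=-\tau^pb_0(v_i,v_j)^p.\label{eqn:zero}
\end{align}
As matrices indexed by $i,j$, the left side of (\ref{eqn:nonzero}) is alternating and the right side
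has rank at most $1$. Both are therefore $0$. The $\omega_a$ are linearly independent, so $h_{a,v}=0$
for $v\neq0$. By (\ref{eqn:zero}), the matrix $(b_0(v_i,v_j)^p)$ lies in the span of the $\omega_a$.
That span is defined by linear equations over $\F_p$, so $b_0=\sum_a\beta_a\omega_a$ with
$\beta_a\in k$. Then (\ref{eqn:zero}) gives $h_{a,0}=-\beta_a^p\tau^p$.

Replace each $Z_a$ by $Z_a'=Z_a+\beta_a\tau$. This does not change the filtration
(Lemma~\ref{same}), the space $\cP$, or the commutators in (c) and (e). The $\sigma$-symbol of
$U_{ij}-1$ is now $\sum_a\omega_a(v_i,v_j)Z_a'$, and
$(Z_a')^p=Z_a^p+\beta_a^p\tau^p\in F^{>p\sigma}$. All five conditions are strict, which completes the
induction.

It remains to let $\sigma$ grow. Put $r=c(p-1)+1$. Every term has $|\alpha|\leq r-1$, so for a
$\sigma$-admissible frame,
\begin{equation}\label{eqn:nilpotent}
 (F^{\sigma})^r\subset F^{r\sigma}\subset t^{\lceil\sigma\rceil}\Lambda .
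\end{equation}
By Lemma~\ref{filtration}, $F^{\sigma}$ is an ideal containing all commutators, so
$I\subset F^{\sigma}$. The ideal $I$ does not depend on the frame, and $\sigma$ is arbitrarily large.
Hence $I^r=0$. Also $I\neq0$, since $kG$ is not commutative.

It follows that every simple module for $\Lambda\ot_{\cO}\oK$ is one dimensional. Let
$\chi,\chi':\Lambda\to\oK$ be $\cO$-algebra homomorphisms, and let $\lambda\in\Lambda$. The algebra
$\Lambda/F^{\sigma}$ is commutative and generated over $\cO$ by the $X_i$, and
$X_i^p\in\cO+F^{\sigma}$ by Lemma~\ref{powers}. So $\lambda^p\in\cO+F^{\sigma}$. The values of $\chi$
and $\chi'$ are integral over $\cO$. By (\ref{eqn:nilpotent}), their values on $F^{\sigma}$ have
$t$-adic valuation at least $\sigma/r$. Thus $\chi(\lambda)^p-\chi'(\lambda)^p$ has valuation at least
$\sigma/r$ for arbitrarily large $\sigma$, and so $\chi=\chi'$. We conclude that
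$\Lambda\ot_{\cO}\oK$ is local.
\end{proof}

We end by exhibiting groups to which the theorem applies.

\begin{ex}\label{heisenberg}
Let $q=p^c$ with $c\geq3$, and let $n\geq2$. Let $G$ be the Heisenberg group of order $q^{2n+1}$. It
consists of the upper unitriangular matrices of size $n+2$ over $\F_q$ whose off-diagonal entries
vanish outside the first row and the last column. Then $V=\F_q^{2n}$ and $C=\F_q$, and the commutator
map is the standard symplectic form. For $v\neq0$, the commutator with $v$ maps $V$ onto $C$. This
gives Condition~\ref{conditions}(a).

To check (b), extend scalars to $\overline{\F}_p$. Then $V$ becomes a direct sum
$V_1\oplus\cdots\oplus V_c$, with one summand for each embedding of $\F_q$. After a change of basis of
their span, we may assume that $\omega_a$ is a nondegenerate form on $V_a$, extended by $0$. A
hyperplane $H$ is the kernel of the trace $\nu$ of a nonzero $\F_q$-linear form, so
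$\nu=\sum_a\nu_a$ with $0\neq\nu_a\in V_a^*$. Suppose that
$\nu\wedge\sum_a\delta_a\wedge\omega_a=0$, and write $\delta_a=\sum_{a'}\delta_{aa'}$ with
$\delta_{aa'}\in V_{a'}^*$. For $a\neq a'$, the component in $\Wedge^3V_a^*\ot V_{a'}^*$ gives
$$
 (\delta_{aa}\wedge\omega_a)\ot\nu_{a'}=(\nu_a\wedge\omega_a)\ot\delta_{aa'} .
$$
Since $\dim V_a\geq4$, multiplication by $\omega_a$ is injective on $V_a^*$. So
$\delta_{aa}\ot\nu_{a'}=\nu_a\ot\delta_{aa'}$. Therefore $\delta_a$ is a multiple of $\nu$, that is,
$\delta_a|_H=0$. Thus every deformation of $kG$ is local. The smallest of these groups has order
$p^{15}$.
\end{ex}

\begin{cor}\label{count}
Fix a prime $p$.
\begin{itemize}
\item[(i)] For $4\leq c\leq d^2/7$, the proportion of $c$-tuples of alternating forms on $\F_p^d$ that
satisfy Conditions~\ref{conditions} tends to $1$ as $d\to\infty$, uniformly in $c$.
\item[(ii)] There are at least $p^{\frac{2}{27}m^3-O(m^2)}$ isomorphism classes of groups $G$ of order
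$p^m$ such that, for every field $k$ of characteristic $p$, every deformation of $kG$ is local.
\end{itemize}
\end{cor}

\begin{proof}
Choose the forms uniformly at random. For $v\neq0$, the map
$(\omega_a(\cdot,v))_a:V/\langle v\rangle\to\F_p^c$ is uniformly distributed. There are at most
$p^{2c}$ planes in $\F_p^c$. So Condition~\ref{conditions}(a) fails with probability at most
$$
 p^{\,d+2c-(c-2)(d-1)}=p^{\,d+4-(c-2)(d-3)}\leq p^{10-d}.
$$
Now fix a hyperplane $H$, and put $n=d-1$. At most $p^{r(c+n)}$ tuples $(\delta_a)\in(H^*)^c$ span a
subspace $W$ of dimension $r\geq1$. For each of them, $\sum_a\delta_a\wedge\omega_a|_H$ is uniformly
distributed in $W\wedge\Wedge^2H^*$, which has dimension
$$
 \binom n3-\binom{n-r}3\geq\frac rn\binom n3=\frac{r(n-1)(n-2)}6 .
$$
So Condition~\ref{conditions}(b) fails with probability at most $p^d\sum_{r\geq1}p^{-r\gamma}$, where
$\gamma=(n-1)(n-2)/6-c-n\geq d^2/42-O(d)$. This proves (i).

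Every tuple $\omega=(\omega_a)$ satisfying Conditions~\ref{conditions} comes from a special group.
Indeed, take the central extension of $\F_p^d$ by $\F_p^c$ defined by a bilinear cocycle $\beta$ with
$\beta(s,s')-\beta(s',s)=\omega(s,s')$. Its center is $\F_p^c$ by (a). So is its commutator subgroup,
since (b) implies that the $\omega_a$ are linearly independent. Isomorphic groups give tuples in the
same orbit of $\GL_d(\F_p)\times\GL_c(\F_p)$. Take $d=\lfloor2m/3\rfloor$ and $c=m-d$, as in Higman's
count~\cite{H}. For large $m$ we obtain at least
$$
 \tfrac12\,p^{\,cd(d-1)/2-c^2-d^2}=p^{\frac2{27}m^3-O(m^2)}
$$
isomorphism classes, and Theorem~\ref{main-theorem} applies to each of them.
\end{proof}

It was reported in~\cite{GS2} that the conjecture had been verified for groups of order less than
$32$, with one exception of order $27$. Since $Q_8$, $Q_{16}$, and $\SL_2(\F_3)$ were later regarded
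as open cases~\cite{BG,Gi,S2}, we do not rely on that report.

\begin{cor}\label{thirty-two}
If $k$ is algebraically closed and $|G|<32$, then $kG$ has a separable deformation. If $k$ is any
field of characteristic $2$ and $G=D_8\circ Q_8$, of order $32$, then it has none.
\end{cor}

\begin{proof}
The second statement is a case of Theorem~\ref{main-theorem}. For the first, suppose that $G$ has a
normal $p$-complement. Then each block of $kG$ is nilpotent~\cite{BP}, and hence is a matrix algebra
over the group algebra of its defect group~\cite{P}. The defect groups have order at most $p^4$, so
Theorem~\ref{cyclic-ext} applies. Separable deformations also exist if a Sylow $p$-subgroup is
cyclic~\cite{S}, or is normal and abelian~\cite{GS}.

For odd $p$, a group of order less than $32$ with a noncyclic Sylow $p$-subgroup is either a $p$-group
or of order $18$, so these cases suffice. For $p=2$, the groups of order less than $32$ without a
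normal $2$-complement are $A_4$, $A_4\times\Z/2$, $S_4$, and $\SL_2(\F_3)$. The first two have a
normal abelian Sylow $2$-subgroup. The Hecke algebra gives a separable deformation for
$S_4$~\cite{GS2}, and Proposition~\ref{SL23} gives one for $\SL_2(\F_3)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
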